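\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\FM{{\mathbb{F}}}
\def\QM{{\mathbb{Q}}}
\def\ZM{{\mathbb{Z}}}
\def\AM{{\mathbb{A}}}
\def\PM{{\mathbb{P}}}
\def\Bb{{\mathbf B}}
\def\Gb{{\mathbf G}}
\def\Tb{{\mathbf T}}
\def\Ub{{\mathbf U}}
\def\Xb{{\mathbf X}}
\def\Yb{{\mathbf Y}}
\def\OC{{\mathcal O}}
\def\UC{{\mathcal U}}
\def\fin{~$\scriptstyle \blacksquare$\bigskip}
\def\pf{\noindent{\sc Proof}~- }
\def\head#1{\medskip\noindent{\bf #1.}}
\def\sym#1{\langle #1\rangle}
\newenvironment{stat}[1]{\par\bigskip\noindent{\bf #1.}\itshape}{\par\bigskip}

\begin{document}

\title[Closed subvarieties of Deligne-Lusztig varieties]
{Closed subvarieties of Deligne-Lusztig varieties\\ and the failure of Artin vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which varieties occur as closed subvarieties of the Deligne-Lusztig
varieties $\Yb(\nu)$: they are those having an affine morphism to some
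$\mathrm{GL}_n/\Ub_n$ along which the tautological class in $K_1$ becomes torsion.
We also prove that, for every $q$, Artin's vanishing theorem fails by an
arbitrarily large amount on Deligne-Lusztig varieties of the groups
$\mathrm{GL}_N(\FM_q)$.
\end{abstract}

\maketitle

\section{Introduction}

Fix two distinct primes $p$ and $\ell$ and an algebraic closure $\FM$ of $\FM_p$.
A variety is a reduced separated scheme of finite type over $\FM$. Consider a
connected reductive group $\Gb$ over $\FM$ and an isogeny $F$ of $\Gb$, some power
of which is a Frobenius endomorphism. Choose an $F$-stable Borel subgroup $\Bb$,
with unipotent radical $\Ub$, and an $F$-stable maximal torus $\Tb\subset\Bb$.
To $\nu\in N_\Gb(\Tb)$, with image $w$ in the Weyl group $W$, Deligne and Lusztig
\cite{DL} attach the smooth varieties
$$\Xb(w)=\{g\Bb~|~g^{-1}F(g)\in\Bb w\Bb\},\qquad
\Yb(\nu)=\{g\Ub~|~g^{-1}F(g)\in\Ub\nu\Ub\}.$$
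The second is a finite \'etale Galois covering of the first.

\medskip

The variety $\Xb(w)$ is affine when the ground field is large compared with the
Coxeter number \cite[Theorem 9.7]{DL}. It is also affine when $w$ has minimal
length in its $F$-conjugacy class, by Orlik-Rapoport \cite{OR} and He \cite{He}.
Bonnaf\'e and Rouquier \cite{BR} derived this from a criterion in the braid
monoid. Haastert \cite{Ha} showed that $\Xb(w)$ is always quasi-affine, while
Orlik and Rapoport expected that it need not be affine \cite[Remark 5.1]{OR}.

Affineness enters representation theory through Artin's theorem: a perverse sheaf
on an affine variety has no cohomology in positive degrees. Part of this conclusion
is known for all $w$. It holds for the (shifted) constant sheaf
\cite[Corollary 3.3.22]{DMR}, and for local systems with monodromy prime to $p$
(\cite[\S 2]{OR}, together with \cite{He}). One may therefore ask how close to
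affine an arbitrary Deligne-Lusztig variety has to be, and in particular whether
it satisfies Artin's theorem. Our first result answers the last question.

\begin{stat}{Theorem A}
Let $q$ be a power of $p$ and let $m\ge 1$. There are $N\ge1$ and
$w\in\mathfrak S_N$ such that the Deligne-Lusztig variety $\Xb(w)$ of
$\mathrm{GL}_N(\FM_q)$ contains a smooth closed subvariety $Z$ of pure
dimension $3m$ with $H^{4m}(Z,\QM_\ell)\neq 0$.
\end{stat}

So the perverse sheaf $\QM_{\ell,Z}[3m]$ on $\Xb(w)$ has cohomology in degree $m$.
In particular $\Xb(w)$ is not affine, and is not even a union of $m$ affine open
subsets.

\medskip

Our second result describes all the closed subvarieties. Put $\Gb_n=\mathrm{GL}_n$
and let $\Ub_n$ be its upper unitriangular subgroup. On $\Gb_n$, the letter $F$
stands for the standard Frobenius endomorphism over $\FM_q$. For monomial matrices
$\nu_1,\dots,\nu_r$, we write $\Xb(\nu_1,\dots,\nu_r)$ and $\Yb(\nu_1,\dots,\nu_r)$
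for the Deligne-Lusztig varieties of the group $\Gb_n^r$ with the isogeny
$(g_1,\dots,g_r)\mapsto(g_2,\dots,g_r,F(g_1))$. These are the varieties of
$\mathrm{GL}_n(\FM_q)$ attached to positive braids \cite{DMR}. By homotopy
invariance, $K_1(\Gb_n/\Ub_n)\simeq K_1(\Gb_n)$. Let $\kappa_n\in K_1(\Gb_n/\Ub_n)$
correspond to the class of the universal invertible matrix.

\begin{stat}{Theorem B}
Let $q$ be a power of $p$. The following conditions on a variety $Z$ are equivalent.
\begin{itemize}
\item[(i)] $Z$ is isomorphic to a closed subvariety of $\Yb(\nu)$, for some
$(\Gb,F)$ and some $\nu$.
\item[(ii)] For some $n\ge1$, there is an affine morphism $c:Z\to\Gb_n/\Ub_n$
such that $c^*\kappa_n$ has finite order in $K_1(Z)$.
\item[(iii)] For some $N$, there is a closed immersion of $Z$ in a variety
$\Yb(\nu_1,\dots,\nu_r)$ of $\mathrm{GL}_N(\FM_q)$ whose projection to
$\Xb(\nu_1,\dots,\nu_r)$ is again a closed immersion.
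\end{itemize}
\end{stat}

Condition (ii) involves neither $q$, nor $F$, nor a Weyl group element. The theorem
also describes the closed subvarieties of the $\Xb(w)$ up to finite \'etale
coverings: each of them has such a covering satisfying (ii), and each variety
satisfying (ii) is one of them. We do not know whether one can always take $r=1$
in (iii). For this reason Theorem A requires a quantitative argument, and we do
not deduce it from Theorem B.

\medskip

The starting point is the method of \cite{BR}, which views a Deligne-Lusztig
variety inside a variety of chains of flags in prescribed relative positions.
We regard such chains as an equivalence relation on families of flags over $Z$,
and show that this relation is stably detected by $K_1(Z)$. For rings, the link
between flags and $K$-theory goes back to Volodin and Wagoner; see also
Nori-Srinivas \cite{NS}. Lemma 1 below is a form of Whitehead's lemma, and
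Lemma 6 is a form of the relations between Mennicke symbols. The threefold used
for Theorem A comes from contracting a cycle of rational curves, by analogy with
the cusps of Hirzebruch and Tsuchihashi. Its $H^4$ is detected by the
Mayer-Vietoris argument familiar from Hartshorne's connectedness theorem.

\section{Preliminaries}

\head{Flags}
Let $E$ be a vector bundle of rank $n$ on a variety $Z$. By a {\it flag} on $E$
we mean a chain of subbundles $0=E_0\subset\dots\subset E_n=E$ {\it together with}
isomorphisms $\OC\simeq E_i/E_{i-1}$. A local basis $(e_1,\dots,e_n)$ is
{\it adapted} if $e_i$ is a section of $E_i$ lifting $1$. The standard flag on
$\OC^n$ is called {\it trivial} and is denoted by $t_n$, or by $t$.

Given an exact sequence $0\to A\to E\to B\to0$, flags $a$ on $A$ and $b$ on $B$
define a flag $a*b$ on $E$. We use the same notation for longer filtrations.
When $E=A\oplus B$ we write $a\oplus b$, and $ma$ is the sum of $m$ copies of $a$.

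Two flags $c$, $c'$ on the same bundle are {\it adjacent} if there is a monomial
matrix $\nu\in\Gb_n(\FM)$ such that, locally on $Z$, there is a basis $e$ adapted
to $c$ with $e\nu$ adapted to $c'$. They are {\it linked}, written $c\sim c'$,
if one can go from one to the other by finitely many adjacencies, called
{\it steps}. Two facts will be used constantly.
\begin{itemize}
\item If $a$ is adjacent to $a'$ and $b$ to $b'$, then $a*b$ is adjacent to
$a'*b'$.
\item Flags which differ by a fixed {\it reordering} of a local basis are
adjacent. This applies to $(a*c*b)\oplus d$ and $a*(c\oplus d)*b$. It also applies
to $a\oplus b$ and $b\oplus a$, once $A\oplus B$ is identified with $B\oplus A$.
\end{itemize}

In the next lemma the flags are exchanged but the bundles stay in place. The
flags $a$ and $b$ may have rank zero.

\begin{stat}{Lemma 1}
Let $E$ be filtered with successive quotients $A$, $D$, $B$. Let $a$, $b$ be flags
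on $A$, $B$ and let $d$, $d'$ be flags on $D$. The flags $(a*d*b)\oplus d'$ and
$(a*d'*b)\oplus d$ on $E\oplus D$ are linked in six steps.
\end{stat}

\pf After a reordering at each end, it is enough to link $d\oplus d'$ to
$d'\oplus d$ on $D\oplus D$ in four steps. The group $\Gb_2(\FM)$ acts on
$D\oplus D$, and $\Ub_2(\FM)$ fixes both flags. Set
$g_\lambda=\left(\begin{smallmatrix}1&\lambda\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
Then $g_\lambda(d'\oplus d)$ is adjacent to $d\oplus d'$, and likewise with $d$
and $d'$ interchanged. Since $g_1g_{-1}g_1=\mathrm{diag}(1,-1)$, consecutive terms of
$$d\oplus d',\quad g_1(d'\oplus d),\quad g_1g_{-1}(d\oplus d'),\quad
g_1g_{-1}g_1(d'\oplus d),\quad d'\oplus d$$
are adjacent.\fin

\head{Affine flags}
The adapted bases of a flag $c$ of rank $n$ form a $\Ub_n$-torsor $Z_c\to Z$. We
call $c$ {\it affine} if the variety $Z_c$ is affine. This depends only on the
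isomorphism class of $c$. If $c$ is affine, so is $a*c*b$, because
$Z_{a*c*b}\to Z_c$ is a torsor under a unipotent group.

A flag $c$ on $\OC^n$ is the same thing as a morphism $c:Z\to\Gb_n/\Ub_n$. The
base change of this morphism to $\Gb_n$ is $Z_c\to\Gb_n$, so the flag is affine
if and only if the morphism is. In that case $Z$ is also affine over the flag
variety of $\Gb_n$. The flag $F(c)=F\circ c$ is the inverse image of $c$ under
the absolute $q$-th power Frobenius of $Z$. The operation $F$ preserves adjacency
and isomorphism. It preserves affineness, since $F$ is finite on $\Gb_n/\Ub_n$.

A chain of $r$ steps from $c$ to $F(c)$ defines a morphism
$Z\to\Yb(\nu_1,\dots,\nu_r)$ with first component $c$. If $c$ is affine, the
resulting morphism $Z\to\Xb(\nu_1,\dots,\nu_r)$ is affine.

\head{Closed immersions}
Block diagonal matrices give a closed immersion
$$\Xb(\nu_1,\dots,\nu_r)\times\Xb(\nu'_1,\dots,\nu'_r)\longrightarrow
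\Xb(\nu_1\oplus\nu'_1,\dots,\nu_r\oplus\nu'_r),\leqno{\boldsymbol{(1)}}$$
which lifts to the varieties $\Yb$.

\begin{stat}{Proposition 2}
Let $\varphi:Z\to\Xb(\nu_1,\dots,\nu_r)$ be an affine morphism. There is a closed
immersion of $Z$ in a variety $\Xb(\nu'_1,\dots,\nu'_r)$, with the same $r$ and
$q$. It lifts to $\Yb(\nu'_1,\dots,\nu'_r)$ if $\varphi$ lifts to
$\Yb(\nu_1,\dots,\nu_r)$.
\end{stat}

\pf The variety $\Xb=\Xb(\nu_1,\dots,\nu_r)$ is quasi-affine, being the quotient
by a finite group of a subvariety of $(\Gb_n/\Ub_n)^r$. Cover it by finitely many
affine open sets $\{g\neq0\}$, with $g\in\OC(\Xb)$. Their inverse images in $Z$
are affine, with rings $\OC(Z)[1/g]$. So finitely many functions on $Z$ define,
with $\varphi$, a closed immersion $Z\to\Xb\times\AM^s$.

We have $\Yb(1,\dots,1,\nu)=\Yb(\nu)$. By (1), it remains to find a morphism
$\AM^1\to\Yb(\nu)$ whose projection to $\Xb(\nu)$ is a closed immersion. Let
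$\nu\in\Gb_3$ be the antidiagonal permutation matrix and write $\nu=g^{-1}F(g)$.
If $u_{ij}(z)$ denote the elementary matrices, then
$$u_{21}(-z)\,\nu\,u_{21}(z^q)=u_{23}(z^q)\,\nu\,u_{23}(-z),$$
so $z\mapsto gu_{21}(z)\Ub_3$ takes values in $\Yb(\nu)$. Its projection to the
flag variety is an isomorphism onto a projective line with one point removed. The
quasi-affine variety $\Xb(\nu)$ cannot contain the whole line, so the image is
closed in $\Xb(\nu)$.\fin

\section{Proof of Theorem B}

It is clear that (iii) implies (i).

\head{Vanishing of the tautological class}
Let us show that (i) implies (ii). We may take $Z=\Yb(\nu)$. The variety
$Y'=\{g\in\Gb~|~g^{-1}F(g)\in\Ub\nu\Ub\}$ is a $\Ub$-torsor over $Z$. It is finite
over the affine space $\Ub\nu\Ub$, hence affine. Choose a closed embedding
$\rho:\Gb\to\Gb_n$ with $\rho(\Ub)\subset\Ub_n$, and let $c:Z\to\Gb_n/\Ub_n$ be the
induced morphism. Then $Z_c=Y'\times^\Ub\Ub_n$. Its projection to
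$\Ub\backslash\Ub_n$ is affine, as one sees after base change to $\Ub_n$.
Homogeneous spaces of unipotent groups are affine, so $c$ is affine.

As $Z$ is smooth, $K_1(Z)\simeq K_1(Y')$. Let $R$ be the representation ring of
$\Gb$ tensored with $\QM$, and $I$ its augmentation ideal. Restricting a
representation to $Y'$ gives an invertible matrix over $\OC(Y')$, whence a linear
map $\delta:R\to K_1(Y')\otimes\QM$. The image of $c^*\kappa_n$ is $\delta(\rho)$,
so it suffices to prove that $\delta=0$.

We have $\delta(V\otimes V')=\dim(V)\delta(V')+\dim(V')\delta(V)$. Hence $\delta$
vanishes on $\QM\oplus I^2$. The map $g\mapsto g^{-1}F(g)$ on $Y'$ factors through
an affine space, whose $K_1$ is the torsion group $\FM^\times$. Hence
$\delta\circ F^*=\delta$.

Some power $F^j$ acts on the character group $X$ of $\Tb$ as multiplication by an
integer $Q>1$. Identify $R$ with $\QM[X]^W$ and let $J$ be the augmentation ideal
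of $\QM[X]$. It is the radical of $I\QM[X]$, so $J^s\subset I^2\QM[X]$ for some
$s$. Averaging over $W$ gives $I\cap J^s\subset I^2$. Thus $I/I^2$ is a subquotient
of $J/J^s$, on which the eigenvalues of $F^j$ are among $Q,\dots,Q^{s-1}$.
Therefore $(F^j)^*-1$ is invertible on $I/I^2$, and $\delta=0$.

\head{Flags and $K_1$}
Until Proposition 5, we assume given an affine flag $h$ on $\OC^n$, with $n\ge1$.
Then $Z$ is affine over $\Gb_n/\Ub_n$, hence quasi-affine. Let $\pi:Z_h\to Z$ be the
torsor of $h$. A finite dimensional $\Ub_n$-module $V$ has an associated bundle
$E_V$. A $\Ub_n$-invariant flag of $V$ gives a flag $h_V$ on $E_V$, and two choices
give adjacent flags by the Bruhat decomposition of $\mathrm{GL}(V)$. The sheaf
$\pi_*\OC$ is the union of the $E_V$, where $V$ runs over the finite dimensional
submodules of $\FM[\Ub_n]$ containing $1$.

Let $\UC$ be the category of vector bundles on $Z$ which admit a flag. It is
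closed under extensions, so it is an exact category.

\begin{stat}{Lemma 3}
The map $K_1(\UC)\to K_1(Z)$ is an isomorphism.
\end{stat}

\pf Let $0\to A\to E\to B\to0$ be an exact sequence of vector bundles with
$A\in\UC$. Since $Z_h$ is affine, $\mathrm{Ext}^1(B,A\otimes\pi_*\OC)=0$. So, for
some $V$ containing $1$, the inclusion $A\to A\otimes E_V$ extends to $E$. Our
sequence therefore maps, by the identity on $A$, to the exact sequence
$$0\to A\to A\otimes E_V\to A\otimes E_{V/\FM}\to0$$
of $\UC$. This is Keller's criterion \cite[Theorem 12.1]{Ke} for
$D^b(\UC)\to D^b(\mathrm{Vect}\,Z)$ to be fully faithful.

Since $Z$ is quasi-affine, $D^b(\mathrm{Vect}\,Z)$ is the category of perfect
complexes, and it is generated by $\OC$ as a thick subcategory. So every object is
a direct summand of an object of $D^b(\UC)$. An exact functor with these two
properties induces isomorphisms on $K_i$ for $i\ge1$, by derived invariance and
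cofinality (\cite[1.9.8 and 1.10.1]{TT}, \cite{Sch}).\fin

Recall that a determinant functor from an exact category $\mathcal E$ to a Picard
groupoid is a functor $\det$ defined on isomorphisms, together with isomorphisms
$\det B\otimes\det A\simeq\det E$ for all exact sequences $0\to A\to E\to B\to0$.
These must be natural, associative for filtrations, and compatible with the
symmetry for direct sums. Deligne showed that there is a universal one, and that
the automorphism group of any object of its target is $K_1(\mathcal E)$
(\cite[\S 4]{De}; see also \cite{MTW}).

For the universal functor, a flag $c$ on a bundle $E$ of rank $s$ gives an
isomorphism $\iota_c:(\det\OC)^{\otimes s}\to\det E$. For two flags on $E$, put
$\kappa(c,c')=\iota_c^{-1}\iota_{c'}$. This is an element of $K_1(\UC)$ or of
$K_1(Z)$. It is additive for direct sums and commutes with inverse images, and
$\kappa(t,gt)$ is the class of the matrix $g$. Consequently
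$\kappa(t,c)=c^*\kappa_s$ for a flag $c$ on $\OC^s$.

\begin{stat}{Lemma 4}
If $\kappa(c,c')=0$ in $K_1(Z)$, then $c\oplus d\sim c'\oplus d$ for some flag $d$
on some bundle.
\end{stat}

\pf Consider isomorphism classes of triples $(E,c,c')$, where $c$ and $c'$ are
flags on $E$, each taken up to linkage. They form a monoid under $\oplus$, which is
commutative by reordering. Let $\Gamma$ be its quotient by the submonoid of triples
$(D,d,d)$: two elements are identified if they become equal after adding such a
triple to each. Write $[c,c']$ for the class of $(E,c,c')$. By construction,
$[c,c']=0$ if and only if $c\oplus d\sim c'\oplus d$ for some $d$.

By Lemma 1,
$$[c,c']+[c',c'']=[c\oplus c',c'\oplus c'']=[c\oplus c',c''\oplus c']=[c,c''].$$
In particular $\Gamma$ is a group. Lemma 1 also gives $[a*b,a'*b]+[a',a]=0$ and
$[a'*b,a'*b']+[b',b]=0$, so that
$$[a*b,a'*b']=[a,a']+[b,b'].$$

By the first formula, each $E\in\UC$ determines a $\Gamma$-torsor $\tau(E)$ with
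a point $\tau(c)$ for each flag $c$ on $E$, such that $\tau(c')-\tau(c)=[c,c']$.
It is functorial for isomorphisms. By the second formula, an exact sequence gives
a well-defined isomorphism $\tau(B)\otimes\tau(A)\to\tau(E)$ sending
$\tau(b)\otimes\tau(a)$ to $\tau(a*b)$. These isomorphisms are associative because
$*$ is, and compatible with the symmetry because $a\oplus b$ and $b\oplus a$ differ
by a reordering. So $\tau$ is a determinant functor with values in $\Gamma$-torsors.
By universality, there is a homomorphism $K_1(\UC)\to\Gamma$ sending $\kappa(c,c')$
to $[c,c']$. We conclude with Lemma 3.\fin

The bundle carrying $d$ need not be free. We now replace $d$ by a multiple of $h$.

\begin{stat}{Proposition 5}
Let $h$ be an affine flag on $\OC^n$, with $n\ge1$. If $\kappa(c,c')=0$ in
$K_1(Z)$, then $c\oplus mh\sim c'\oplus mh$ for all large $m$.
\end{stat}

\pf Let $\preceq$ be the smallest preorder on flags such that $d\preceq d'$
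whenever $d'$ is linked to a flag isomorphic to some $a*d*b$. By reordering, it is
compatible with direct sums. Also $c\oplus(a*d*b)$ is adjacent to $a*(c\oplus d)*b$,
so the relation $c\oplus d\sim c'\oplus d$ passes from $d$ to every $d'\succeq d$.
By Lemma 4, it suffices to show that every flag $d$, on a bundle $D$ of rank $s$,
satisfies $d\preceq mh$ for some $m$. We do this in three steps.

\smallskip

{\it First, $d\preceq sh_V$ for some $V$.} As $Z_h$ is affine, $\pi^*d$ is
isomorphic to the trivial flag. By adjunction we get a map $j:D\to E_V^{\oplus s}$,
for some $V\subset\FM[\Ub_n]$ containing $1$, which sends $D_i$ into
$E_V^{\oplus i}$ and induces the inclusion $\OC\subset E_V$ on each successive
quotient. Choose the flag of $V$ to begin with $1$, and let $(d_i)$ be a local
basis adapted to $d$. Then $sh_V$ has a local adapted basis whose $i$-th block
begins with $j(d_i)$. Move these $s$ vectors to the front. The new basis is adapted
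to $d*b$, where $b$ is the flag on $E_V^{\oplus s}/j(D)$ obtained from the images
of the $E_V^{\oplus i}$, whose successive quotients are $E_{V/\FM}$.

\smallskip

{\it Second, $h_V\preceq\bigoplus_i h^{\otimes k_i}$ for some integers $k_i\ge0$.}
Here tensor products of flags are ordered lexicographically. The standard module
of $\Ub_n$ is faithful and has trivial determinant, so $V$ is a subquotient of a
module $V'=\bigoplus_i(\FM^n)^{\otimes k_i}$. One invariant flag of $V'$ gives a flag
$a*h_V*b$, another gives $\bigoplus_i h^{\otimes k_i}$, and these two are adjacent.

\smallskip

{\it Third, each $h^{\otimes k}$ is $\preceq$ a multiple of $h$.} This is clear for
$k\le1$. Let $h'$ be a flag on $\OC^{n'}$. For the filtration induced by $h$, we have
$h\otimes h'=h'*\dots*h'$. Applying Lemma 1 to each of the $n$ layers, and then
reordering, we get
$$(h\otimes h')\oplus nt_{n'}\sim(h\otimes t_{n'})\oplus nh'\sim n'h\oplus nh'.$$
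So $h\otimes h'\preceq n'h\oplus nh'$, and we conclude by induction on $k$.\fin

\head{Linking a flag to its Frobenius image}
Assume (ii). Replacing the flag $c$ by a multiple, we may assume that
$\kappa(t,c)=0$, where $t$ has the same rank as $c$. Put $c'=F(c)$. It is affine,
and $\kappa(t,c')=0$ by inverse image under the absolute Frobenius. Apply
Proposition 5 with $h=c$ and with $h=c'$. For large $m$,
$$c'\oplus mc\sim t\oplus mc\qquad\text{and}\qquad c\oplus mc'\sim t\oplus mc'.$$
By Lemma 1, the terms of a direct sum of flags on copies of one bundle can be
permuted up to linkage. Using each relation $m$ times, we obtain
$$mt\oplus mc~\sim~mc'\oplus mc~\sim~mc'\oplus mt~\sim~mt\oplus mc'.$$
So the affine flag $mt\oplus mc$ is linked to its image under $F$. This gives a
morphism $Z\to\Yb(\nu_1,\dots,\nu_r)$ whose projection to $\Xb(\nu_1,\dots,\nu_r)$
is affine. A lift of a closed immersion along a separated morphism is a closed
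immersion, so Proposition 2 gives (iii). This proves Theorem B.

\section{Proof of Theorem A}

We now have to reach the Frobenius image in a single step. This will be done by
bounding the lengths of certain chains.

\head{Chains of bounded length}
Let $c$, $c'$ be flags on free bundles. A {\it stable chain of length $r$} from $c$
to $c'$ is a sequence $c\oplus t_a=c_0,c_1,\dots,c_r=c'\oplus t_b$ in which $c_i$ is
adjacent to a flag isomorphic to $c_{i-1}$. In this section, $c\approx c'$ means
that there is such a chain whose length is bounded by an {\it absolute} constant,
independent of $Z$ and of all other data. Chains can be followed simultaneously: any
number of stable chains of length $r$ give one of length $r+2$ between the direct
sums, the two extra steps being reorderings. We may therefore add arbitrarily many
instances of a relation $\approx$. Transitivity will be used only a bounded number
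of times.

If $x,y\in\OC(Z)$ have no common zero, let $\sym{x,y}$ be the flag $t*t$ on $\OC^2$
defined by the Koszul sequence $0\to\OC\to\OC^2\to\OC\to0$ of $(x,y)$.

\begin{stat}{Lemma 6}
Let $u\in\OC(Z)^\times$ and $v\in\OC(Z)$. Whenever the symbols are defined, we have
$$\sym{x,y}\approx\sym{y,x},\qquad\sym{x,y}\approx\sym{x,uy+vx},\qquad
\sym{x,y_1\cdots y_s}\approx\bigoplus_{j=1}^s\sym{x,y_j}.$$
The last bound is independent of $s$.
\end{stat}

\pf If two exact sequences $0\to\OC^a\to\OC^{a+b}\to\OC^b\to0$ are isomorphic, their
flags $t*t$ are related by $\approx$. Indeed, the isomorphism carries one of them to
$c*c'$, where $c$ and $c'$ are isomorphic to trivial flags, and we apply Lemma 1
twice. This proves the first two relations.

Let $M$ be an $s\times s$ matrix over $\OC(Z)$ such that $x$ and $\det M$ have no
common zero. The maps $z\mapsto(xz,Mz)$ and $(z_1,z_2)\mapsto xz_2-Mz_1$ form an
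exact sequence
$$S(M):\qquad 0\to\OC^s\to\OC^s\oplus\OC^s\to\OC^s\to0.$$
Its isomorphism class is unchanged when $M$ is multiplied on either side by an
invertible matrix. Suppose that $M$ is upper triangular. Let $a_j$ be the image of
the $j$-th basis vector of the first term. Let $b_j$ be a local lift, in
$\OC^j\oplus\OC^j$, of the $j$-th basis vector of the last term. The basis
$(a_1,\dots,a_s,b_1,\dots,b_s)$ is adapted to $t*t$, while $(a_1,b_1,\dots,a_s,b_s)$
is adapted to $\bigoplus_j\sym{x,M_{jj}}$. So these flags are adjacent.

Apply this to the bidiagonal matrix with $y_1,\dots,y_s$ on the diagonal and $1$
just above it, and to the equivalent matrix $\mathrm{diag}(y_1\cdots y_s,1,\dots,1)$.
Since $\sym{x,1}$ is isomorphic to a trivial flag, the third relation follows.\fin

In particular,
$$F^r\sym{x,y}=\sym{x^{q^r},y^{q^r}}\approx q^{2r}\sym{x,y},\leqno{\boldsymbol{(2)}}$$
with a bound independent of $q$ and $r$.

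\begin{stat}{Proposition 7}
Let $e$ be an affine flag on $\OC^n$. Assume that there is a stable chain of length
$r\ge1$ from $e$ to $F^r(e)$. Then some finite \'etale covering of $Z$ is isomorphic
to a closed subvariety of a variety $\Xb(w)$ of $\mathrm{GL}_N(\FM_q)$, with
$w\in\mathfrak S_N$.
\end{stat}

\pf Let $e_0,\dots,e_r$ be the chain. Then $e_0$ is affine and $e_r=F^r(e_0)$. Put
$f_i=F^{r-i}(e_i)$, so that $f_0=f_r$. For $i\ge1$, the flag $F(f_i)$ is adjacent to
a flag isomorphic to $f_{i-1}$. The flag $f=f_1\oplus\dots\oplus f_r$ is affine; let
$N$ be its rank. Concatenate the local bases giving these $r$ adjacencies, and
compose the block diagonal monomial matrix with a cyclic permutation of the blocks.
This shows that $F(f)$ is adjacent to a flag isomorphic to $f$, that is, to $gf$ for
some $g:Z\to\Gb_N$.

By Lang's theorem, there is a finite \'etale covering $Z'\to Z$ and a morphism
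$\gamma:Z'\to\Gb_N$ with $F(\gamma)^{-1}\gamma=g$. On $Z'$, the flag $F(\gamma f)$ is
adjacent to $F(\gamma)gf=\gamma f$. As $\gamma f$ is affine, it defines an affine
morphism $Z'\to\Xb(w)$. Now apply Proposition 2.\fin

\head{A threefold}
The next proposition does not involve reductive groups.

\begin{stat}{Proposition 8}
Let $\alpha\ge8$ be an integer. There are a smooth threefold $Z$, an integer $P\ge1$
and functions $x_i\in\OC(Z)$, for $i\in\ZM/5$, no two of which have a common zero,
with the following properties.
\begin{itemize}
\item[(a)] $H^4(Z,\QM_\ell)\neq0$.
\item[(b)] For every $i$, the open subset $\{x_ix_{i+2}x_{i+4}\neq0\}$ is affine.
\item[(c)] For every $i$, there are units $u_i$, $v_i$ of $\OC(Z)$ such that,
modulo $x_i$,
\begin{align*}
(x_{i+2}^5x_{i+3}^\alpha)^P&\equiv u_i\,(x_{i+1}x_{i+4})^P,\\
(x_{i+1}^5x_{i+2}^{\alpha+1})^P&\equiv v_i\,(x_{i+3}^6x_{i+4}^\alpha)^P.
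\end{align*}
\end{itemize}
\end{stat}

\pf {\it A cycle of curves.} Take ten planes $\Pi_i\subset\PM^3$ in general position,
indexed by $\ZM/10$. The lines $L_i=\Pi_i\cap\Pi_{i+1}$ form a cycle. On each $L_i$,
blow up the six points $L_i\cap\Pi_j$ with $j\notin\{i-1,i,i+1,i+2\}$.

Next, in each $\Pi_i$, take $\alpha-5$ general lines through one of the six chosen
points of $L_{i-1}$. The strict transform of such a line meets the strict transform
of the cycle in just one point. This point is on the strict transform of $L_i$, and
the two curves are transverse there inside the strict transform of $\Pi_i$. Remove
the points, if any, where two of the new curves meet; they are off the cycle. Then
blow up all the new curves.

We get a smooth threefold $X$. Let $D_i$ and $C_i=D_i\cap D_{i+1}\simeq\PM^1$ be the
strict transforms of $\Pi_i$ and $L_i$, and let $C=\bigcup C_i$. Each of the six
points lowers the degrees of both $D_i$ and $D_{i+1}$ on $C_i$ by one. Each of the
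$\alpha-5$ curves lowers only that of $D_i$. Hence
$$D_i\cdot C_i=-\alpha,\qquad D_{i+1}\cdot C_i=-5,\qquad
D_{i-1}\cdot C_i=D_{i+2}\cdot C_i=1,\leqno{\boldsymbol{(3)}}$$
and the other $D_j$ do not meet $C_i$. Let $E_i$ and $E'_i$ be the exceptional
divisors over two of the curves taken in $\Pi_i$. Each meets $C$ transversally in a
single point. These two points are distinct, lie on $C_i$, and lie on no $D_j$ other
than $D_i$ and $D_{i+1}$.

\smallskip

{\it Contraction.} Let $D^+$ be the sum of the $D_i$ with $i$ even, and $D^-$ the sum
of the others. Replacing $X$ by a neighbourhood of $C$, we have $C=D^+\cap D^-$. This
holds as schemes, since the right side is a generically reduced local complete
intersection. By (3), the degrees of $D^\pm$ on the $C_i$ are $1-\alpha$ and $-4$. So
the conormal bundle of $C$ is a sum of two ample line bundles.

By a theorem of Artin \cite[Theorems 3.1 and 6.2]{Ar}, a connected proper local
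complete intersection with ample conormal bundle can be contracted to a point in the
category of algebraic spaces. Take an affine \'etale neighbourhood $(V,y)$ of that
point, with $y$ the only point above it, and replace $X$ by its base change. The new
$X$ is separated and \'etale over the old one, so it is a smooth variety. We now have
a proper morphism $f:X\to V$, with $V$ affine and $f^{-1}(y)=C$, which is an
isomorphism over $V\setminus\{y\}$.

We shall freely shrink $V$ to an affine neighbourhood of $y$. This removes any given
closed subset of $X$ disjoint from $C$. So we may assume that $X$ is connected, that
all the $E_i$ and $E'_i$ are pairwise disjoint, and that $E_i$ meets $D_j$ only for
$j\in\{i,i+1\}$. An effective divisor of positive degree on each $C_i$ is $f$-ample,
so its complement is affine. We put
$$Z=X\setminus(D^+\cup D^-).$$

\smallskip

{\it Proof of} (a). The complements of $\sum E_i$ and of $\sum E'_i$ are affine and
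cover $X$. So each of $X$, $X\setminus D^+$ and $X\setminus D^-$ is a union of two
affine threefolds, and has no cohomology in degrees $\ge5$. The Mayer-Vietoris
sequence of $X\setminus C=(X\setminus D^+)\cup(X\setminus D^-)$ gives a surjection
$$H^4(Z,\QM_\ell)\longrightarrow H^5(X\setminus C,\QM_\ell)\simeq H^6_C(X,\QM_\ell).$$
Since $C$ is proper, the last group is dual to $H^0(C,\QM_\ell)$ up to a twist, and is
non-zero. This argument remains valid when $V$ is shrunk.

\smallskip

{\it The functions.} We claim that a line bundle $L$ on $X$ of degree zero on each
$C_i$ has a trivial power, after shrinking $V$. Let $\mathcal I$ be the ideal of $C$.
Choose $n_0\ge1$ such that $H^1(C,\mathcal I^n/\mathcal I^{n+1})=0$ for $n\ge n_0$.
On the proper curve defined by $\mathcal I^{n_0}$, the bundle $L$ gives an
$\FM$-point of $\mathrm{Pic}^0$. This point has finite order, because $\FM$ is
algebraic over $\FM_p$. So a power of $L$ has a nowhere vanishing section on that
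curve, and the section lifts successively to all higher thickenings. By the theorem
on formal functions, this power has a section on $X$ with no zero on $C$. The claim
follows.

For $i\in\ZM/5$, put $\bar D_i=D_i+D_{i+5}$ and $\bar E_i=E_i+E_{i+5}$. For
$g\in\QM^{\ZM/5}$, put
$$(\Delta g)_i=\alpha g_i+5g_{i+1}-g_{i-1}-g_{i+2},\qquad
\Lambda(g)=\sum_i g_i\bar D_i+\sum_i(\Delta g)_i\bar E_i.$$
By (3), $\Lambda(g)$ has degree zero on each component of $C$. Since $\alpha>7$, the
matrix $\Delta$ is strictly diagonally dominant, hence invertible. Let
$(\varepsilon_i)$ be the standard basis of $\QM^{\ZM/5}$. By the claim, there are an
integer $k\ge1$ and rational functions $x_i$ on $X$ with
$\mathrm{div}(x_i)=k\Lambda(\Delta^{-1}\varepsilon_i)$. On $Z$, the divisor of $x_i$
is $k\bar E_i$. So the $x_i$ are regular on $Z$ and have pairwise disjoint zero sets.

\smallskip

{\it Proof of} (b). By (3), $\bar D_i$ has degree $1$ on $C_j$ when $j\equiv i+1$ or
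$i+3$ modulo $5$. So, for $b\gg a\gg0$, the divisor
$$a\bar D_i+D^++D^-+b(\bar E_i+\bar E_{i+2}+\bar E_{i+4})$$
has positive degree on every $C_j$. Its complement is the open set in (b).

\smallskip

{\it Proof of} (c). We treat $i=0$, the other cases being the same. For integral $g$,
the monomial $\prod_j x_j^{(\Delta g)_j}$ has divisor $k\Lambda(g)$. For
$g=\varepsilon_3$ and $g=\varepsilon_2-\varepsilon_4$, these monomials are
$$\frac{x_2^5x_3^\alpha}{x_1x_4}\qquad\text{and}\qquad
\frac{x_1^5x_2^{\alpha+1}}{x_3^6x_4^\alpha}.$$
Let $\theta=M/M'$ be either of these fractions. Its divisor involves only $\bar D_2$,
$\bar D_3$, $\bar D_4$ and the $\bar E_j$ with $j\neq0$. All of these are disjoint
from $\bar E_0$, so $\theta$ restricts to a unit on $\bar E_0$.

The morphism $\bar E_0\to V$ is finite, and is a closed immersion over
$V\setminus\{y\}$. Hence the image of $\OC(V)$ contains
$\mathfrak m_y^a\OC(\bar E_0)$ for some $a$. A power of $\theta$ takes the value $1$
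at both points of $\bar E_0$ above $y$. A further $p^s$-th power, with $s$ large, lies
in $1+\mathfrak m_y^a\OC(\bar E_0)$. So for some $P$, the function $\theta^P$ agrees
on $\bar E_0$ with some $u\in\OC(V)$ such that $u(y)=1$. Shrink $V$ so that $u$ is a
unit. The function $M^P-uM'^P$ on $Z$ vanishes on $\bar E_0\cap Z$. For $p^s\ge k$,
its $p^s$-th power $M^{Pp^s}-u^{p^s}M'^{Pp^s}$ is therefore divisible by $x_0$.
Finally, take a common multiple of the ten exponents obtained in this way.\fin

\head{Conclusion}
Let $r\ge1$, to be chosen below. Put $K=q^{2r}$ and apply Proposition 8 with
$\alpha=7K$. Consider the flags
$$S_1=P\bigoplus_{i\in\ZM/5}\sym{x_i,x_{i+1}},\qquad
S_2=P\bigoplus_{i\in\ZM/5}\sym{x_i,x_{i+2}}.$$
A subset of $\ZM/5$ meeting every pair $\{i,i+1\}$ contains some $\{i,i+2,i+4\}$. By
(b), the morphism $Z\to(\PM^1)^5$ with components $(x_i:x_{i+1})$ is therefore
affine. So is its lift to $(\Gb_2/\Ub_2)^5$, which is closed in $\Gb_{10}/\Ub_{10}$.
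Hence $S_1$ is an affine flag.

Apply Lemma 6 to the congruences (c) and sum over $i$. We obtain
$$2S_1\approx(\alpha+5)S_2,\qquad
5S_1\oplus(\alpha+1)S_2\approx\alpha S_1\oplus6S_2.$$
Take $\alpha+5$ copies of the second relation, and use the first to eliminate $S_2$
on both sides. This gives
$$AS_1\approx BS_1,\qquad\text{where}\quad A=7\alpha+27,\quad B=\alpha^2+5\alpha+12.$$
Note that $B-KA=8K+12>0$. The flag $e=(B-A)S_1$ is affine. Using (2) for the last
relation, we have
\begin{align*}
e&=(B-KA)S_1\oplus(K-1)AS_1\\
&\approx(B-KA)S_1\oplus(K-1)BS_1=Ke\approx F^r(e).
\end{align*}

So there is an absolute constant $r_0$ such that, whatever the value of $r$, this
construction gives a stable chain of length at most $r_0$ from $e$ to $F^r(e)$. Choose
$r=r_0$, and repeat terms if necessary to make the length exactly $r$. By
Proposition 7, a finite \'etale covering $Z'$ of $Z$ is a closed subvariety of some
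$\Xb(w)$ for $\mathrm{GL}_N(\FM_q)$. The trace map shows that $H^4(Z,\QM_\ell)$
injects into $H^4(Z',\QM_\ell)$, which is thus non-zero by (a). This proves Theorem A
for $m=1$. For general $m$, take $(Z')^m$, and use (1) and the K\"unneth formula.

\end{document}
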